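\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\avg}{avg}

\title{Expansion of Random Graphs:\\ Boundedly Many Choices Suffice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alon's conjecture on random regular graphs and Friedman's conjecture on random coverings concern models in which an edge may end at any of about $n$ vertices. We determine when they remain true if each edge is confined to a list of bounded size, prescribed in advance.

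Fix $3\le d<D$, and let $H$ be any $D$-regular graph with at most one cycle in each ball of radius $r\gg\log\log n$. We compute, up to $o(1)$, the largest non-trivial eigenvalue of a uniformly random $d$-regular spanning subgraph of $H$. In particular, deleting a random perfect matching from a Ramanujan graph of large girth leaves a nearly Ramanujan graph.

For coverings of an arbitrary base graph, with lists of any fixed size $D\ge3$, we give a necessary and sufficient condition for the optimal bound $\rho+o(1)$. We also obtain strong convergence, and show that the radius $\log\log n$ cannot be lowered. Averaging over the lists recovers the theorems of Friedman and of Bordenave--Collins, and hence Puder's bounds $2\sqrt{d-1}+1$ and $\sqrt3\rho$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Random $d$-regular graphs}

For a $d$-regular graph $\Gamma$ on $n$ vertices, let $\lambda(\Gamma)$ be the norm of its adjacency operator on the functions of sum zero. It is always at least $2\sqrt{d-1}-o(1)$. Alon \cite{Alo86} conjectured that a uniformly random $\Gamma$ attains this bound asymptotically almost surely (a.a.s.), and Friedman \cite{Fri08} proved it. Puder \cite[Theorem 1.1]{Pud15} obtained $2\sqrt{d-1}+1$ by a much shorter argument, which extends to irregular graphs. Shorter proofs of the optimal bound followed in \cite{Bor20,CGTV24}. Huang, McKenzie and Yau \cite{HMY24} showed that the error has order $n^{-2/3}$ and found its limit law.

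We ask what survives when $\Gamma$ must lie inside a given graph $H$ of \emph{bounded} degree, called the \emph{host}. A \emph{$d$-factor} of $H$ is a $d$-regular spanning subgraph. A random $d$-factor carries only $O(n)$ bits of randomness, and its edges are strongly dependent. Its law has in general no symmetry, and there are no explicit formulas to feed into the trace method.

Call a sequence of graphs \emph{untangled} if, for some $r=r(n)$ with $r/\log\log n\to\infty$, every ball of radius $r$ contains at most one cycle. Loops and double edges count as cycles. Let
\[
g_d(\alpha)=\begin{cases}2\sqrt{d-1}&\alpha\le\sqrt{d-1},\\ \alpha+\frac{d-1}{\alpha}&\alpha\ge\sqrt{d-1}\end{cases}
\]
be the function in the cogrowth formula. For a $D$-regular graph $H$, let $\alpha(H)$ be the least $\alpha\ge\sqrt{D-1}$ with $g_D(\alpha)\ge\lambda(H)$.

\begin{thm}\label{thm:reg}
Fix $3\le d<D$. Let $H$ be an untangled $D$-regular graph on $n$ vertices which has a $d$-factor, and let $\Gamma$ be a uniformly random $d$-factor of $H$. Then a.a.s.
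\[
\lambda(\Gamma)=g_d\Big(\frac{d-1}{D-1}\,\alpha(H)\Big)+o(1).
\]
In particular, $\lambda(\Gamma)\le2\sqrt{d-1}+o(1)$ a.a.s.\ if and only if
\begin{equation}\label{eq:threshold}
\lambda(H)\le\frac{D+d-2}{\sqrt{d-1}}+o(1).
\end{equation}
For bipartite $H$ the same holds with $\lambda$ taken over the functions that sum to zero on each side.
\end{thm}

The constant in \eqref{eq:threshold} exceeds $2\sqrt{D-1}$, so the property of being nearly Ramanujan is inherited.

\begin{cor}
If $H$ is untangled and $\lambda(H)\le2\sqrt{D-1}+o(1)$, then for every $3\le d<D$ almost all $d$-factors of $H$ satisfy $\lambda\le2\sqrt{d-1}+o(1)$.
\end{cor}

For example, fix $p$ and delete a random perfect matching from the $(p+1)$-regular Ramanujan graph $X^{p,q}$ of \cite{LPS88}. What remains a.a.s.\ has $\lambda\le2\sqrt{p-1}+o(1)$ as $q\to\infty$. Such graphs were studied by de la Harpe and Musitelli \cite{HM05}; the perturbation argument used there gives $2\sqrt p+1$.

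\subsection*{Random coverings of a fixed base graph}

Let $\Omega$ be a finite connected graph. An $n$-covering $\Gamma$ of $\Omega$ has a fibre $\{i\}\times[n]$ over each vertex $i$, and a perfect matching between the two relevant fibres over each edge. In the model $\mathcal C_{n,\Omega}$ the matchings are independent and uniform. A function is \emph{new} if it sums to zero on each fibre. Let $\lambda_A(\Gamma)$ and $\lambda_M(\Gamma)$ be the spectral radii of the adjacency and Markov operators on new functions. Let $\rho_A$ and $\rho_M$ be their spectral radii on the universal covering tree.

Friedman \cite{Fri03} conjectured that $\lambda_A(\Gamma)\le\rho_A+o(1)$ a.a.s.\ in $\mathcal C_{n,\Omega}$. Puder \cite[Theorems 1.4, 1.5]{Pud15} proved the bound $\sqrt3\rho+o(1)$ for both operators, and $\rho_A+0.84$ for regular $\Omega$. Bordenave and Collins \cite{BC19} proved the conjecture, together with the strong convergence of random permutations. There are now also polynomial rates \cite{CGTV24}, tail probabilities \cite{Par26} and a local law \cite{HX26}.

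A \emph{$D$-host over $\Omega$} is a graph $H$ with the same fibres, which has a $D$-regular bipartite graph $H_e$ over each edge $e$. Over a loop, the two sides of $H_e$ are copies of one fibre. A \emph{random covering inside $H$} consists of independent uniformly random perfect matchings of the graphs $H_e$. Thus every point has only $D$ possible images under each permutation.

For a directed edge $a$ of $\Omega$, let $W_a$ be the corresponding biadjacency matrix divided by $D$. We regard it as a matrix on $V(H)$ with one non-zero block. Let $\mu(H)$ be the largest norm of a $W_a$ on new functions. Let $\gr(\Omega)$ be the exponential growth rate of the number of non-backtracking paths in $\Omega$. It equals $d-1$ if $\Omega$ is $d$-regular.

\begin{thm}\label{thm:cov}
Fix $\Omega$ and $D\ge3$. Let $H$ be an untangled $D$-host, and suppose that $\mu=\limsup\mu(H)$ satisfies $\mu<1$ and $\mu^2\gr(\Omega)\le1$. Then a random covering inside $H$ a.a.s.\ satisfies
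\[
\lambda_A(\Gamma)=\rho_A+o(1)\qquad\text{and}\qquad\lambda_M(\Gamma)=\rho_M+o(1).
\]
\end{thm}

The spectral condition here looks at each $H_e$ separately. There is also an exact condition. For a reduced path $w=a_1\cdots a_j$ in $\Omega$ put $W_w=W_{a_1}\cdots W_{a_j}$; for the empty path at a vertex, take the projection onto its fibre. Define the deterministic operator
\[
M_t=\sum_{w}\#\{\text{walks of length $t$ in $\Omega$ that reduce to $w$}\}\cdot W_w .
\]

\begin{thm}\label{thm:exact}
Fix $\Omega$, $D\ge3$ and $\theta\ge\rho_A$. Let $H$ be an untangled $D$-host with $\limsup\mu(H)<1$. A random covering inside $H$ satisfies $\lambda_A(\Gamma)\le\theta+o(1)$ a.a.s.\ if and only if
\begin{equation}\label{eq:moments}
\limsup_{n\to\infty}\|M_t\|_{\rm new}\le\theta^t\qquad\text{for every fixed }t.
\end{equation}
\end{thm}

We prove both theorems for operators with matrix coefficients. This yields the following.

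\begin{cor}\label{cor:strong}
Fix $D\ge3$. Let $H$ be an untangled $D$-host over the bouquet of $k\ge2$ loops, with $\mu(H)\le(2k-1)^{-1/2}+o(1)$. Let $\sigma_1,\dots,\sigma_k$ be the permutation matrices of a random covering inside $H$, restricted to the functions of sum zero. Then for every $*$-polynomial $P$, the norm $\|P(\sigma_1,\dots,\sigma_k)\|$ converges in probability to the norm of $P$ in the regular representation of the free group $\mathbf F_k$.
\end{cor}

The radius in the definition of an untangled host is optimal.

\begin{prop}\label{prop:radius}
For every $k\ge2$ and every large fixed $D$, there are $c>0$ and $D$-hosts $H$ over the bouquet of $k$ loops with the following properties. They satisfy $\mu(H)\le(2k-1)^{-1/2}$, every ball of radius $c\log\log n$ has at most one cycle, and a random covering inside $H$ is a.a.s.\ disconnected.
\end{prop}

The classical theorems are averages of ours. Let each $H_e$ be a union of $D$ independent uniform matchings. By symmetry, a random covering inside this random host has exactly the law $\mathcal C_{n,\Omega}$. A.a.s., $H$ has at most one cycle in each ball of radius $c\log n$ (a standard first moment estimate, see \cite{LS10,BC19}), and $\mu(H)\le(2\sqrt{D-1}+0.84)/D$ by \cite[Corollary 1.6]{Pud15}. For large $D$, Theorem \ref{thm:cov} therefore gives Friedman's conjecture.

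Similarly, choose a simple $D$-regular graph $H$ and a $d$-factor $\Gamma$ uniformly among all such pairs, with $D-d$ even. Then $\Gamma$ is asymptotically uniform \cite{BeC78}, and the law of $H$ is contiguous to the uniform one \cite[Section 4]{Wor99}. For large $D$, the bound $2\sqrt{D-1}+1$ implies \eqref{eq:threshold}, and Alon's conjecture follows.

Conversely, the classical theorems give information only about almost every host, and none about a given one. For the classical models themselves we do not improve the known error terms.

The closest earlier results are of two kinds. Mohanty, O'Donnell and Paredes \cite{MOP20} treat random $2$-coverings of a regular graph with at most one cycle in each ball of radius $\gg(\log\log n)^2$. O'Donnell and Wu \cite{OW20} extend this to matrix coefficients. There too the choices are bounded, but they are independent signs. Bowen \cite{Bow26} finds the strong limit of random permutations with prescribed statistics on boundedly many vertex classes. In his model outliers appear above a Kesten--Stigum threshold, as they do in \cite{BLM18} and in Theorem \ref{thm:reg}, but each point has linearly many possible images. See Table \ref{tab}.

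\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Model & Choices per edge & Bound & Reference\\
\hline\hline
$d$-regular; $\mathcal C_{n,\Omega}$ & order $n$ & $\rho+1$; $\sqrt3\rho+o(1)$ & \cite{Pud15}\\
$d$-regular; $\mathcal C_{n,\Omega}$ & order $n$ & $\rho+o(1)$ & \cite{Fri08,BC19}\\
$d$-regular & order $n$ & $\rho+n^{-2/3+o(1)}$ & \cite{HMY24}\\
block model & order $n$ & exact limit & \cite{Bow26}\\
$2$-coverings & $2$, independent & $\rho+o(1)$ & \cite{MOP20,OW20}\\
\hline
$d$-factor of a host & any fixed $D>d$ & exact limit & Theorem \ref{thm:reg}\\
covering inside a host & any fixed $D\ge3$ & exact criterion & Theorem \ref{thm:exact}\\
\hline
\end{tabular}
\caption{Here $\rho$ is the spectral radius of the covering tree of the random graph.}\label{tab}
\end{table}

\section{Overview of the Proof}

We outline the upper bound in Theorem \ref{thm:reg}. Colour the edges of $\Gamma$ red and the other edges of $H$ blue. Suppose that outliers occur with probability at least a fixed power of $1/n$.

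\subsection*{Step I: A window of outliers}
By the pigeonhole principle, some short interval has an expected number of eigenvalues that at most doubles when the interval is slightly widened. We sample an eigenfunction $v$ from this interval. Its eigenvalue is close to $1/\gamma+(d-1)\gamma$ for some $|\gamma|<1/\sqrt{d-1}$.

\subsection*{Step II: Cavity values}
To a red edge from $x$ to $y$ attach the \emph{cavity value} $v(x)-\gamma v(y)$. For an outlier, the two cavity values of a red edge must be correlated. Moreover, a cavity value is approximated by a functional of very small norm, supported behind $x$. This makes it insensitive to a change of a few edges elsewhere, including the edge $xy$ itself.

\subsection*{Step III: Long switchings}
A host of large girth has no local switchings. However, a red and a blue edge at the same vertex can be exchanged along an alternating cycle of length $O(\log^2n)$. Suitably weighted, this operation almost preserves the uniform measure.

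\subsection*{Step IV: Correlations spread through the host}
The eigenvalue equation moves the correlation along red paths, multiplying it by $1/((d-1)\gamma)$ at each step. By Steps II and III the colours do not matter. So the same holds along all non-backtracking paths of $H$.

\subsection*{Step V: The spectrum of the host}
Along paths of $H$, correlations decay at least at the rate $\alpha(H)/(D-1)$. Comparing the two rates gives the theorem.

\medskip
The switching method goes back to McKay \cite{McK81}. Alternating paths are used to study perfect matchings of expanders in \cite{ENO21,GJ23}. Resampling edges to derive spectral identities is central to \cite{BHY19,HMY24}. Cavity values are the usual passage to the non-backtracking operator, as in \cite{Ana17,BC19}. Lemma \ref{lem:thin} is in the spirit of \cite{BL13}.

Section \ref{sec:prelim} fixes the setting. Step III is carried out in Section \ref{sec:switch}, Steps I, II and IV in Section \ref{sec:corr}, and Step V in Sections \ref{sec:reg} and \ref{sec:cov}. Section \ref{sec:radius} proves Proposition \ref{prop:radius}.

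\section{Preliminaries: Hosts, Trees and Short Cycles}\label{sec:prelim}

\subsection{A common setting}

Each undirected edge gives two directed edges $h,\bar h$. We write $h^-$ and $h^+$ for the origin and terminus of $h$. Directed edges of $\Omega$ are called \emph{types}. The host has vertex set $V=V(\Omega)\times[n]$, and each vertex over $a^-$ is the origin of $D$ edges of type $a$. A \emph{factor} colours the undirected edges so that exactly $\kappa$ of these $D$ edges are red. We take a uniformly random factor $\Gamma$ in one of two cases.
\begin{itemize}
\item[(F)] $\kappa=d$. Either $\Omega$ has one vertex and a single type $a=\bar a$, or, for bipartite hosts, it has two vertices and one edge.
\item[(C)] $\kappa=1$, $D\ge3$, and $\Omega$ is a finite connected graph.
\end{itemize}
In both cases $\kappa(D-\kappa)\ge2$. All components of all factors have the same universal cover $T$, as a tree with types. We define $W_a$ and $\mu(H)$ as above, so that $\mu(H)=\lambda(H)/D$ in case (F). In Sections \ref{sec:switch} and \ref{sec:corr} we assume $\limsup\mu(H)<1$.

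Fix $m\times m$ matrices $c_a=c_{\bar a}^*$ for the types and $c_i=c_i^*$ for the vertices of $\Omega$. Edges and vertices of $H$ inherit all such data from $\Omega$. For $v:V\to\C^m$ put
\[
(Av)(x)=c_xv(x)+\sum_{h\ {\rm red},\ h^-=x}c_hv(h^+).
\]
This operator is self-adjoint and preserves the new functions. From now on $\lambda_A(\Gamma)$ is its norm on them, $A_T$ is the same operator on $T$, and $\rho=\|A_T\|$. Implied constants may depend on all fixed data. All $o(1)$ terms are uniform over factors and vertices.

\subsection{Green functions}

Delete from $T$ an edge $h$ of type $a$, and let $T_a$ be the component of $h^-$, rooted there. The compression of $A_T$ to $T_a$ has norm at most $\rho$. For complex $|z|>\rho$, let $\gamma_a(z)$ be the root entry of its resolvent. Let $G_i(z)$ be a diagonal entry of $(z-A_T)^{-1}$ over $i$. By the Schur complement formula these $m\times m$ matrices are invertible, and
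\begin{equation}\label{eq:schur}
G_i^{-1}=z-c_i-\kappa\sum_{b^-=i}c_b\gamma_{\bar b}c_{\bar b},\qquad
\gamma_a^{-1}=G_{a^-}^{-1}+c_a\gamma_{\bar a}c_{\bar a}.
\end{equation}
Let $\kappa_{ab}$ be the number of edges of type $b$ at the root of $T_a$. It equals $\kappa-\one_{a=b}$ if $a^-=b^-$, and $0$ otherwise.

If $y\in T_a$ is reached from the root along the types $b_1,\dots,b_j$, put
\[
\zeta_y=\gamma_ac_{b_1}\gamma_{\bar b_1}c_{b_2}\cdots\gamma_{\bar b_{j-1}}c_{b_j}.
\]
The resolvent entry from the root to $y$ is $\zeta_y\gamma_{\bar b_j}$. Only powers at least $j$ in the Neumann series contribute to it, so
\begin{equation}\label{eq:decay}
\sum_{y\text{ at depth }j}\|\zeta_y\|^2=O_z\big((\rho/|z|)^{2j}\big).
\end{equation}

\subsection{Vertices near short cycles}

Balls $B(x,\cdot)$ are induced subgraphs of $H$, and $\Delta$ is the maximal degree of $H$. We may assume $r\le\log n$. Choose even integers $s,\ell$ with
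\[
\log\log n\ll s\ll\ell\ll r,
\]
where each ratio tends to infinity. In a graph with one cycle, a non-backtracking path cannot return to the cycle after leaving it, and can go round it in only two directions. This gives the following.

\begin{lem}\label{lem:two}
Let $j\le r$. Among the non-backtracking paths of length $j$ from $x$, at most two end at a given vertex, and at most two end on the cycle of $B(x,r)$.
\end{lem}

Call $x$ \emph{good} if $B(x,2\ell)$ is a tree. Call a set \emph{thin} if it has at most $\Delta^{4\ell}$ vertices in each ball of radius $r/2$. Balls of radius $3\ell$ are thin. So is the set $Y_0$ of vertices within distance $\ell$ of a vertex that is not good. Indeed, if $x\in Y_0\cap B(y,r/2)$, then $B(x,3\ell)$ contains the unique cycle of $B(y,r)$.

By Lemma \ref{lem:two}, a ball of radius $r/2$ has at least $2^{r/2-2}$ vertices, so there are at least $2^{r/3}$ good vertices. Any finitely supported function on $T$ can be copied to the vicinity of a good vertex, and the copy is within $O(n^{-1/2})$ of a new function. Hence every factor satisfies
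\begin{equation}\label{eq:AB}
\lambda_A(\Gamma)\ge\rho-o(1).
\end{equation}

\begin{lem}\label{lem:thin}
Let $K(x,y)=\sum_{\pi}K_\pi$ be a self-adjoint operator, where $\pi$ runs over the non-backtracking paths of bounded length from $x$ to $y$ in $H$. Suppose that the operator $\tilde K$ with entries $K_\pi$ on the universal cover of $H$ has norm at most a constant $\varrho$. Fix $\varepsilon>0$. If $v$ is a unit eigenfunction of $K$ with eigenvalue $|\nu|\ge\varrho+\varepsilon$, then $\|\one_Yv\|=o(1)$ for every thin set $Y$.
\end{lem}

\begin{proof}
Take an even $j$ of order $r$ such that $\tilde K^j$ has range at most $r/2$. By Lemma \ref{lem:two}, each entry of $K^j$ is a sum of at most $r+2$ entries of $\tilde K^j$. Bounding the norm by row sums gives
\[
\|\one_Yv\|^2\le\nu^{-j}\|\one_YK^j\one_Y\|\le\Delta^{4\ell}(r+2)(\varrho/\nu)^j=o(1).\qedhere
\]
\end{proof}

The lemma applies to $K=A$ with $\varrho=\rho$, since $\Gamma$ lifts to a union of copies of $T$.

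\section{Switching Along Long Cycles}\label{sec:switch}

Put $J=2\lceil\log^2n\rceil$ and $\tau=\kappa(D-\kappa)$. Fix a factor and a type $a$. A \emph{circuit of type $a$ at $x$} is a closed walk $\omega=(e_1,\dots,e_{2L})$ from $x$, with $3J\le L\le4J$, whose odd edges are red of type $a$ and whose even edges are blue of type $\bar a$. It never backtracks. Its \emph{weight} is
\[
\wt(\omega)=n\,2^{-J}\binom{J}{L-3J}\,\tau^{-L}.
\]
For $S\subseteq V$, call $\omega$ \emph{$S$-clean} if it is a simple cycle and does not visit $S$ at any time strictly between $\ell$ and $2L-\ell$.

Exchanging the colours on an $S$-clean circuit gives another factor $\Gamma'$. The reversed walk $\omega'=(\bar e_{2L},\dots,\bar e_1)$ is an $S$-clean circuit of $\Gamma'$, of the same type and weight. Thus
\begin{equation}\label{eq:inv}
(\Gamma,\omega)\longmapsto(\Gamma',\omega')
\end{equation}
is a weight-preserving involution.

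\begin{lem}\label{lem:circ}
The following hold for every factor and every type $a$, with $x$ ranging over the fibre of $a^-$.
\begin{enumerate}
\item For each of the $\tau^2$ possible values of $(e_1,e_2,e_{2L-1},e_{2L})$, the circuits at $x$ with this value have total weight $(1+o(1))\tau^{-2}$.
\item If $x$ is good and $|S|\le2^{\ell/4}$, the circuits at $x$ that are not $S$-clean have total weight $o(1)$.
\item For every positive measure $p$ on $V$ we have $\sum_x\sum_{\omega\text{ at }x}\wt(\omega)p(\omega)=O(J)\,p(V)$. Here $p(\omega)$ is the measure of the vertex set of $\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $P_1$ and $P_2$ be the doubly stochastic $n\times n$ matrices of a uniform red step and a uniform blue step of type $a$. Then $W_a$ is a convex combination of $P_1$ and $P_2$. A \emph{round}, meaning a red step of type $a$ followed by a blue step of type $\bar a$, has transition matrix $Q=P_1P_2^*$.

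Let $\phi$ be a real unit vector of sum zero, and put $\psi=P_2^*\phi$ and $q=\langle\phi,Q\phi\rangle$. If $q>0$, then $q\le\|\psi\|\le1$. Both $\langle\phi,P_1\psi\rangle=q$ and $\langle\phi,P_2\psi\rangle=\|\psi\|^2$ are then at least $q\|\psi\|$. Hence $\langle\phi,W_a\psi\rangle\ge q\|\psi\|$, and so $q\le\mu(H)$.

It follows that $\bar Q=(1+Q)/2$ has squared norm at most $(1+\mu(H))/2$ on vectors of sum zero. Therefore all entries of $\bar Q^J$ are $(1+o(1))/n$. The weight in (1) is $n\tau^{-2}$ times an entry of $Q^{3J-2}\bar Q^J$, which proves (1). The middle term of the binomial expansion of $\bar Q^J$ also gives
\begin{equation}\label{eq:flat}
n\,Q^{J/2}(y,y')=O(J)\qquad\text{for all }y,y'.
\end{equation}

(2) First consider the two-sided random alternating walk $(x_i)_{|i|\le8J}$ with $x_0=x$ and uniform steps. Any prescribed continuation by $\ell$ steps, at either end, has probability at most $\tau^{-\ell/2}\le2^{-\ell/2}$. By Lemma \ref{lem:two}, each of the following events has probability at most $2^{1-\ell/2}$:
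\begin{itemize}
\item $x_i$ is a given vertex, for a given $|i|>\ell$;
\item $x_i$ lies on a cycle of length at most $2\ell$, for a given $|i|>\ell$;
\item $x_i=x_j$, for given $i,j$ with $j-i>2\ell$.
\end{itemize}
For the last event, reveal last the $\ell$ steps leading to $x_j$ if $j\ge\ell$, and those leading to $x_i$ otherwise.

A repetition with $j-i\le2\ell$ forces a visit to a cycle of length at most $2\ell$. Since $x$ is good, no such visit occurs at a time $|i|\le\ell$. So the probability that the walk repeats a vertex, or visits $S$ at a time $|i|>\ell$, is $O(J^22^{-\ell/4})$.

Now fix $L$ and two times $i,j$ at which a circuit fails to be clean; for a visit to $S$ take $i=j$. The times $0,i,j$ cut the circuit into at most three arcs, and one of them contains $J/2$ consecutive rounds. Sum over these rounds using \eqref{eq:flat}. The rest of the circuit is a two-sided walk through $x$ which exhibits the failure. Summing over $i,j$ and $L$, the weight in (2) is $O(J^52^{-\ell/4})=o(1)$.

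(3) Rotating a circuit by whole rounds preserves its weight. So by (1), the visits at even times contribute $O(J)p(V)$. A vertex visited at an odd time is adjacent to one visited at an even time, and degrees are bounded.
\end{proof}

The next two statements are needed only for lower bounds.

\begin{lem}\label{lem:marg}
Let $h,h'$ be edges of the same type leaving a good vertex. Let the event $\mathcal E$ be determined by the colours of at most $2^{\ell/4-1}$ edges. Suppose that none of these edges lies on a non-backtracking path of length $\ell$ that starts with $h$ or $h'$. Then
\[
\P(\mathcal E,\ h\text{ red})=(1+o(1))\,\P(\mathcal E,\ h'\text{ red}).
\]
\end{lem}

\begin{proof}
Let $S$ be the set of endpoints of these edges. An $S$-clean circuit with $\{e_1,\bar e_{2L}\}=\{h,h'\}$ uses none of them, so \eqref{eq:inv} preserves $\mathcal E$. It exchanges the colours of $h$ and $h'$. Whenever these colours differ, such circuits have total weight $(1+o(1))/\tau$. Hence
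\[
\P(\mathcal E,\ h\text{ red},\ h'\text{ blue})=(1+o(1))\,\P(\mathcal E,\ h'\text{ red},\ h\text{ blue}).
\]
Add the probability that $\mathcal E$ holds and both edges are red.
\end{proof}

\begin{cor}\label{cor:paths}
Consider a non-backtracking path of fixed length $j\ge1$ that starts outside $Y_0$. In case (F) it is red with probability $\frac dD\big(\frac{d-1}{D-1}\big)^{j-1}+o(1)$. In case (C) it is red with probability $D^{-j}+o(1)$ if its sequence of types is reduced, and never otherwise. For two such paths at distance more than $\ell$, these events have covariance $o(1)$.
\end{cor}

\begin{proof}
Reveal the edges in order, conditioning on the earlier ones being red. At each step consider the edges of the required type that do not backtrack. The number of red ones among them is known. By Lemma \ref{lem:marg} they are asymptotically equally likely to be red.
\end{proof}

\section{The Correlations of an Outlier}\label{sec:corr}

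Throughout this section fix $\theta\ge\rho$, and suppose that for some $\varepsilon,q>0$ and infinitely many $n$,
\begin{equation}\label{eq:contra}
\P\big(\lambda_A(\Gamma)\ge\theta+\varepsilon\big)\ge n^{-q}.
\end{equation}
We pass to subsequences freely.

\subsection{The window and the cavity values}

Put $\delta=(\log n)^{-3}$, and let $N(I)$ count the new eigenvalues in an interval $I$. Since $\|A\|=O(1)$, there is $\lambda_n$ with $|\lambda_n|\ge\theta+\varepsilon$ such that the intervals $I_j=[\lambda_n-j\delta,\lambda_n+j\delta]$ satisfy $\E N(I_1)\ge n^{-q-1}$. Since $N=O(n)$, some $j=O(\log n)$ has $\E N(I_{j+1})\le2\,\E N(I_j)$.

Put $I=I_{j+1}$. Let $f:\mathbb R\to[0,1]$ be $\delta^{-1}$-Lipschitz, equal to $1$ on $I_j$ and to $0$ off $I$. We may assume $\lambda_n\to\lambda$. Unless another argument is shown, Green functions are evaluated at $\lambda$, where they are Hermitian.

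For each factor choose an orthonormal basis of new eigenfunctions $v$, with eigenvalues $\lambda_v$. Put
\[
\Psi=\sum_vf(\lambda_v)vv^*,\qquad \Pi=\sum_{\lambda_v\in I}vv^*,\qquad p(S)=\sum_{\lambda_v\in I}\|\one_Sv\|^2 .
\]
Then
\begin{equation}\label{eq:double}
\E\,p(V)\le2\,\E\tr\Psi .
\end{equation}
For a function $X$ of the pair $(\Gamma,v)$, write $\E_fX=\E\sum_vf(\lambda_v)X(\Gamma,v)\big/\E\tr\Psi$. This is an expectation with respect to a probability measure.

The \emph{cavity value} of $v$ at a red edge $h$ is
\[
u_h=v(h^-)-\gamma_hc_hv(h^+).
\]
For a blue edge $h$, let $u_h$ be the average of the cavity values of the red edges with the same origin and type. Then $\sum_h|u_h|^2=O(1)$. Since $v$ is new, $u$ sums to zero over the edges of each type.

Let $e$ be a red edge leaving $x$, and let $h$ run over the red edges leaving $x$. The eigenvalue equation and \eqref{eq:schur} give
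\begin{equation}\label{eq:nb}
\sum_{h}c_hu_{\bar h}=G_x^{-1}v(x)+(\lambda_v-\lambda)v(x),\qquad
\sum_{h\ne e}c_hu_{\bar h}=\gamma_e^{-1}u_e+(\lambda_v-\lambda)v(x).
\end{equation}
Now let $e$ be an edge of type $a$ leaving $x$, of either colour. Let $E_b$ be the set of edges of type $b$ leaving $x$, other than $e$. If $\lambda_v\in I$, then
\begin{equation}\label{eq:nb2}
u_e=\gamma_a\sum_{b:\ \kappa_{ab}>0}\kappa_{ab}\,c_b\avg_{h\in E_b\ {\rm red}}u_{\bar h}+o(|v(x)|).
\end{equation}
For red $e$ this is \eqref{eq:nb}, and for blue $e$ it follows by averaging \eqref{eq:nb}.

Let $w=a_1\cdots a_j$, $j\ge1$, be the sequence of types of a non-backtracking path in $T$. Define
\begin{equation}\label{eq:Phi}
\Phi(w)=\lim_{n\to\infty}\E_f\sum_{h_1\text{ red of type }a_1}\ \avg_{h_2,\dots,h_j}\ u_{\bar h_j}u_{h_1}^* .
\end{equation}
The average is over all non-backtracking paths $(h_1,\dots,h_j)$ of type $w$ in $H$, whatever their colours. Each step of such a path is given by a doubly stochastic matrix between two classes of edges. So these expressions are bounded uniformly in $w$ and $n$, and all the limits exist along a subsequence.

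\begin{prop}\label{prop:main}
Assume \eqref{eq:contra}. Then $\Phi(a)\ne0$ for some type $a$. Moreover, if $w$ ends in $a$, then
\begin{equation}\label{eq:rec}
\Phi(w)=\gamma_{\bar a}\sum_{b}\kappa_{\bar ab}\,c_b\,\Phi(wb),
\end{equation}
where terms with $\kappa_{\bar ab}=0$ are omitted.
\end{prop}

The rest of this section proves the proposition.

\subsection{The correlation does not vanish}

Suppose that $\Phi(a)=0$ for all $a$. Write $[\,\cdot\,]_a$ for the limit of $\E_f$ of a sum over the red edges $h$ of type $a$. Put
\[
y_h=c_hu_{\bar h},\qquad \Sigma_x=\sum_{h\ {\rm red},\ h^-=x}y_h,\qquad R_a=[u_hu_h^*]_a,\qquad Y_a=[y_hy_h^*]_a=c_aR_{\bar a}c_a^* .
\]
By \eqref{eq:nb}, $u_h=\gamma_h(\Sigma_{h^-}-y_h)$ up to an error that is $o(1)$ in $\ell^2$. So $\Phi(a)=0$ implies $[y_h\Sigma_{h^-}^*]_a=Y_a$. Summing this over the types with a given origin gives $[\Sigma_{h^-}\Sigma_{h^-}^*]_a=\kappa\sum_{b^-=a^-}Y_b$. Expanding $R_a$, we obtain
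\[
R_a=\gamma_a\Big(\kappa\sum_{b^-=a^-}Y_b-Y_a\Big)\gamma_a=\sum_b\kappa_{ab}\,\gamma_ac_bR_{\bar b}c_b^*\gamma_a .
\]
Iterating $j$ times gives $\|R_a\|\le\max_b\|R_b\|\sum_y\|\zeta_y\|^2$, with $y$ at depth $j$ in $T_a$. By \eqref{eq:decay}, all the $R_a$ vanish. The first identity in \eqref{eq:nb} now gives $\E_f\|v\|^2\to0$, which contradicts $\|v\|=1$.

\subsection{Stability of the cavity values}

Put $\eta=(\rho/|\lambda_n|)^s$. This is smaller than every fixed power of $1/\log n$. For a red edge $h$, let $A_h$ be the operator of $\Gamma$ with that edge deleted, and define
\[
Z_h:\ell^2(V;\C^m)\to\C^m,\qquad Z_hv=\lambda_n^{-s}(A_h^sv)(h^-).
\]
This map depends only on the red edges within $s$ steps of $h^-$ in $\Gamma-h$.

\begin{lem}\label{lem:Z}
If $B(h^-,s+1)$ is a tree, then $\|Z_h\|\le\eta$, and for $\lambda_v\in I$,
\[
Z_hv=u_h+o\big(|v(h^-)|+|v(h^+)|\big).
\]
\end{lem}

\begin{proof}
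Let $x=h^-$, and let $a$ be the type of $h$. Up to distance $s$ from $x$, the graph $\Gamma-h$ agrees with $T_a$ and does not contain $h^+$. This gives the norm bound. It also shows that for $j<s$,
\[
\lambda_v(A_h^jv)(x)=(A_h^jAv)(x)=(A_h^{j+1}v)(x)+A_h^j(x,x)c_hv(h^+).
\]
Hence
\[
\lambda_v^{-s}(A_h^sv)(x)=v(x)-\sum_{j<s}\lambda_v^{-j-1}A_h^j(x,x)\,c_hv(h^+).
\]
The sum over $j$ of the matrices $\lambda_v^{-j-1}A_h^j(x,x)$ tends to $\gamma_a$. Finally $(\lambda_v/\lambda_n)^s\to1$, because $s\le\log n$ and $I$ has length $O(\log^{-2}n)$.
\end{proof}

Primes will mark the objects attached to a second factor $\Gamma'$, and $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

\begin{lem}\label{lem:pert}
If $Z,\hat Z:\ell^2(V;\C^m)\to\C^m$ have norm at most $\eta$, then
\[
\|Z(\Psi'-\Psi)\hat Z^*\|\le\frac\eta\delta\Big(\|Z\Pi'\|_2\|(A'-A)\Pi'\|_2+\|\hat Z\Pi\|_2\|(A'-A)\Pi\|_2\Big).
\]
\end{lem}

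\begin{proof}
The two eigenbases span the same space, and $v'^*(A'-A)v=(\lambda_{v'}-\lambda_v)v'^*v$. So
\[
\Psi'-\Psi=\sum_{v',v}\varphi(v',v)\,v'v'^*(A'-A)vv^*,\qquad \varphi(v',v)=\frac{f(\lambda_{v'})-f(\lambda_v)}{\lambda_{v'}-\lambda_v},
\]
with $0/0=0$. We have $|\varphi|\le1/\delta$, and $\varphi=0$ unless one of the two eigenvalues is in $I$.

For a fixed $v'$ with $\lambda_{v'}\in I$, orthonormality of the $v$ shows that the sum over $v$ contributes at most $|Zv'|\cdot\delta^{-1}\|(A'-A)v'\|\cdot\eta$. Summing over $v'$ with the Cauchy--Schwarz inequality gives the first term. The remaining pairs have $\lambda_v\in I$, and they give the second term in the same way.
\end{proof}

\subsection{Proof of the recursion}

Write $U(h,h')=\sum_vf(\lambda_v)u_hu_{h'}^*$. Fix $w$ of length $j$ ending in $a$, and a type $b$ with $\kappa_{\bar ab}>0$. Let $\pi=(h_1,\dots,h_j)$ be a non-backtracking path of type $w$ in $H$, ending at $x$. Let $E$ be the set of edges of type $b$ leaving $x$, other than $\bar h_j$.

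Apply \eqref{eq:nb2} to $e=\bar h_j$. To obtain \eqref{eq:rec} we must replace the average over the red edges of $E$ by the average over all of $E$. If $\kappa'\ge1$ is the number of red edges in $E$, the difference of these averages is
\[
\frac1{\kappa'|E|}\sum_{h\in E\ {\rm red}}\ \sum_{h'\in E\ {\rm blue}}(u_{\bar h}-u_{\bar h'}).
\]
Put $\chi_\pi=\one_{h_1\ {\rm red}}/\kappa'$. This depends only on the colours of $h_1$ and $h_j$. By \eqref{eq:double}, it suffices to show that
\begin{equation}\label{eq:goal}
\sum_\pi\E\Big[\chi_\pi\sum_{h\in E\ {\rm red}}\ \sum_{h'\in E\ {\rm blue}}\big(U(\bar h,h_1)-U(\bar h',h_1)\big)\Big]=o\big(\E\,p(V)\big).
\end{equation}

Let $B=B(x,j+2)$. Each $U$ in \eqref{eq:goal} is $O(p(B))$, and $\sum_\pi p(B)=O(p(V))$. The paths for which $x$ is not good contribute $O(\E\,p(Y_0))$, which is $o(\E\,p(V))$ by Lemma \ref{lem:thin}. So assume that $x$ is good.

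Let $S$ be the vertex set of $B(x,2s)$, so that $|S|\le2^{\ell/4}$. Write $\sum^*$ for the sum over the $S$-clean circuits of type $b$ at $x$ with $e_1,\bar e_{2L}\in E$. By Lemma \ref{lem:circ}, those with $(e_1,\bar e_{2L})=(h,h')$ have weight $(1+o(1))/\tau$. Among them, $\bar e_{2L-1}$ is asymptotically uniform over the red edges with the same origin and type as $\bar h'$. These are exactly the edges averaged in $u_{\bar h'}$. Hence the double sum in \eqref{eq:goal} equals
\[
\tau\sideset{}{^*}\sum_\omega\wt(\omega)\big(U(\bar e_1,h_1)-U(\bar e_{2L-1},h_1)\big)+o(p(B)).
\]

Inside the tree $B(x,2s)$, such a circuit consists of two paths leaving $x$, and neither begins with $\bar h_j$. Therefore the involution \eqref{eq:inv} changes neither $\chi_\pi$ nor $Z_{h_1}$. The penultimate edge of $\omega'$ is $\bar e_2$. So the involution gives
\[
\E\Big[\chi_\pi\sideset{}{^*}\sum_\omega\wt(\omega)\,U(\bar e_{2L-1},h_1)\Big]=\E\Big[\chi_\pi\sideset{}{^*}\sum_\omega\wt(\omega)\,U'(e_2,h_1)\Big].
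\]
It remains to compare $U(\bar e_1,h_1)$ with $U'(e_2,h_1)$ when $h_1$ is red.

At the vertex $e_1^+$, the switching replaces the red edge $\bar e_1$ by $e_2$. It leaves the other red edges there, and their branches up to depth $s$, untouched. Thus $Z_{\bar e_1}=Z'_{e_2}=:Z$, and likewise $Z_{h_1}=Z'_{h_1}=:\hat Z$. By Lemma \ref{lem:Z},
\[
U(\bar e_1,h_1)=Z\Psi\hat Z^*+o(p(B)),\qquad U'(e_2,h_1)=Z\Psi'\hat Z^*+o(p'(B)).
\]
The same lemma gives $\|Z\Pi'\|_2^2=O(p'(B))$ and $\|\hat Z\Pi\|_2^2=O(p(B))$.

The operator $A'-A$ has bounded norm and is supported on $\omega$. So $\|(A'-A)\Pi\|_2^2=O(p(\omega))$, and similarly for $\Pi'$. Lemma \ref{lem:pert} now yields
\[
\|U(\bar e_1,h_1)-U'(e_2,h_1)\|\le o(1)\big(p(B)+p'(B)\big)+O(\eta/\delta)\big(p(\omega)+p'(\omega)\big).
\]
Multiply by the weights, sum over $\omega$ and $\pi$, and take expectations. By \eqref{eq:inv}, the primed terms have the same total as the unprimed ones. By Lemma \ref{lem:circ}(1) and (3), this total is $\big(o(1)+O(J\eta/\delta)\big)\E\,p(V)$. Since $J\eta/\delta\to0$, this proves \eqref{eq:goal} and Proposition \ref{prop:main}. \qed

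\section{Completing the Proof for Regular Graphs}\label{sec:reg}

We prove Theorem \ref{thm:reg}. We are in case (F), and $A$ is the adjacency operator. We may assume that $\alpha(H)\to\alpha$, and we put $\beta=\frac{d-1}{D-1}\alpha$.

The operators $(D\pm A_H)-(d\pm A)$ are positive semidefinite, so $d-\lambda(\Gamma)\le D-\lambda(H)$. If $\alpha=D-1$, this gives $\lambda(\Gamma)\to d=g_d(\beta)$. So assume that $\alpha<D-1$. Then $\limsup\mu(H)<1$.

We use a standard bound twice. Let $X$ be $H$ or $\Gamma$, of degree $q+1$. Suppose that new functions $F_j$ satisfy $F_{j+1}=A_XF_j-qF_{j-1}$ for $j\ge2$, as sums over non-backtracking paths of length $j$ do. For every new eigenvalue $\nu$ of $X$, both roots of $z^2-\nu z+q$ have modulus at most $\alpha(X)$. Hence
\begin{equation}\label{eq:cheb}
\|F_j\|=O\big(j\,\alpha(X)^j\big)\big(\|F_1\|+\|F_2\|\big).
\end{equation}

\subsection{The upper bound}

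Assume \eqref{eq:contra} with $\theta=g_d(\beta)$. The scalar $\gamma=\gamma_a$ satisfies $\lambda=1/\gamma+(d-1)\gamma$ and $|\gamma|<1/\sqrt{d-1}$. So $g_d(1/|\gamma|)=|\lambda|>g_d(\beta)$, and therefore $|\gamma|\beta<1$.

Let $\xi_j(h)$ be the sum of $u_{\bar h_j}$ over the non-backtracking paths $(h_1,\dots,h_j)$ of $H$ with $h_1=h$. Put $F_j(x)=\sum_{h^-=x}\xi_j(h)$. The $F_j$ are new, because $u$ sums to zero on each type, and they satisfy the recursion above with $X=H$. Also $\xi_{j+1}(h)=F_j(h^+)-\xi_j(\bar h)$. So \eqref{eq:cheb} gives $\|\xi_{j+1}\|=O(j\,\alpha(H)^j)$.

Consequently $|\Phi(w)|=O\big(j(\alpha/(D-1))^j\big)$ for words $w$ of length $j+1$. Applying \eqref{eq:rec} $j$ times gives
\[
|\Phi(a)|=\big(|\gamma|(d-1)\big)^j\,|\Phi(w)|=O\big(j(|\gamma|\beta)^j\big)\longrightarrow0
\]
for each type $a$. This contradicts Proposition \ref{prop:main}.

\subsection{The lower bound}

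If $\beta\le\sqrt{d-1}$, use \eqref{eq:AB}. Otherwise $\alpha>\sqrt{D-1}$. Let $\phi$ be a real new unit eigenfunction of $A_H$ with eigenvalue $\pm\lambda(H)$. Lemma \ref{lem:thin}, with $K=A_H$, shows that $\phi$ has mass $o(1)$ on every thin set.

Fix $j$. Let $X_j(\Gamma)$ be the sum of $\phi(x)\phi(y)$ over the non-backtracking paths of length $j$ in $\Gamma$, where $x$ and $y$ are the ends of the path. Define $X_j(H)$ in the same way. The paths starting in $Y_0$ contribute $o(1)$. So do the paths within distance $\ell$ of any given path. By Corollary \ref{cor:paths},
\[
\E X_j(\Gamma)=\frac dD\Big(\frac{d-1}{D-1}\Big)^{j-1}X_j(H)+o(1),\qquad \operatorname{Var}X_j(\Gamma)=o(1).
\]
We have $|X_j(H)|\to|x_j|$, where $x_1=g_D(\alpha)$, $x_2=x_1^2-D$ and
\[
x_{j+1}-\alpha x_j=\tfrac{D-1}{\alpha}(x_j-\alpha x_{j-1})\qquad(j\ge2).
\]
Since $x_2-\alpha x_1=(D-1)^2/\alpha^2-1\ge0$, we get $x_j\ge\alpha^j$. Thus $|X_j(\Gamma)|\ge\beta^j-o(1)$ a.a.s.

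On the other hand, \eqref{eq:cheb} gives $|X_j(\Gamma)|=O(j\,\alpha(\Gamma)^j)$. As $j$ is arbitrary, $\alpha(\Gamma)\ge\beta-o(1)$ a.a.s., and so $\lambda(\Gamma)\ge g_d(\beta)-o(1)$.

Finally, $\beta\le\sqrt{d-1}$ means $\alpha\le(D-1)/\sqrt{d-1}$. Applying $g_D$ turns this into \eqref{eq:threshold}. \qed

\section{Completing the Proof for Arbitrary Graphs}\label{sec:cov}

We are now in case (C), with any operator $A$ as in Section \ref{sec:prelim}. The adjacency operator has $c_a=1$ and $c_i=0$. The Markov operator is conjugate, by a function constant on fibres, to the operator with $c_a=(\deg a^-\deg a^+)^{-1/2}$ and $c_i=0$.

Since $\kappa=1$, the value $u_h$ depends only on the origin and type of $h$. So the edges of type $b$ define a new function $u^{b}$, of bounded norm, on the fibre of $b^-$. If $aw$ is reduced and $w$ ends in $b$, the average in the definition \eqref{eq:Phi} of $\Phi(aw)$ is $(W_wu^{\bar b})(h_1^+)u_{h_1}^*$. Hence, for any finite family of $m\times m$ matrices $q_w$ indexed by such words,
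\begin{equation}\label{eq:bounded}
\Big\|\sum_wq_w\Phi(aw)\Big\|=O\Big(\limsup_{n\to\infty}\Big\|\sum_wq_w\otimes W_w\Big\|_{\rm new}\Big).
\end{equation}

\subsection{Proof of Theorem \ref{thm:cov} and Corollary \ref{cor:strong}}

The lower bound is \eqref{eq:AB}. Assume \eqref{eq:contra} with $\theta=\rho$. The vertices $y$ at depth $j$ in $T_{\bar a}$ correspond to the words $w_y$ of length $j$ for which $aw_y$ is reduced. By \eqref{eq:rec}, $\Phi(a)=\sum_y\zeta_y\Phi(aw_y)$. By \eqref{eq:bounded}, $\|\Phi(aw_y)\|=O(\mu^j)$. The Cauchy--Schwarz inequality and \eqref{eq:decay} give
\[
\|\Phi(a)\|\le\Big(\mu\sqrt{\gr(\Omega)}\,\frac{\rho}{|\lambda|}+o_j(1)\Big)^j\longrightarrow0 .
\]
This contradicts Proposition \ref{prop:main}. So $\lambda_A(\Gamma)\to\rho$ in probability for every choice of coefficients, which proves Theorem \ref{thm:cov}.

For the corollary we use Pisier's linearization theorem \cite{Pis18}. It states that if tuples of unitaries $\sigma^{(n)}$ and $\sigma$ satisfy
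\[
\Big\|q_0\otimes1+\sum_iq_i\otimes\sigma_i^{(n)}\Big\|\to\Big\|q_0\otimes1+\sum_iq_i\otimes\sigma_i\Big\|
\]
for all matrices $q_i$ of all sizes, then the norms of all $*$-polynomials converge. Such an expression $X$ has the same norm as $\left(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right)$, which is one of our operators. It suffices to consider countably many coefficients. So every subsequence has a further subsequence along which the hypothesis holds almost surely. \qed

\subsection{Proof of Theorem \ref{thm:exact}}

For a reduced path $w$ in $\Omega$, let $A_T^t(w)$ and $G(w)$ be the entries of $A_T^t$ and of $(z-A_T)^{-1}$ between the ends of a lift of $w$. For general coefficients we put $M_t=\sum_wA_T^t(w)\otimes W_w$. This agrees with the earlier definition.

\paragraph{Sufficiency.}
Assume \eqref{eq:moments} and \eqref{eq:contra}. We work in the Banach algebra $\mathfrak A$ of bounded sequences of operators on new functions, modulo null sequences. Its norm is the $\limsup$ of the norms. The function $\G(z)=\sum_tz^{-t-1}M_t$ is analytic in $|z|>\theta$. For large $|z|$ it equals the absolutely convergent sum $\sum_wG(w)\otimes W_w$.

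Let $\G_\emptyset$ be the part of this sum over the empty words. Let $\G_b$ be the part over the words ending in $b$, and $\G_{ab}$ the part over those that also begin with $a$. We claim that $\G_b$ and $\G_{ab}$ extend analytically to $|z|>\theta$. For reduced words we have
\begin{equation}\label{eq:factor}
G(wb)=G(w)c_b\gamma_{\bar b}(z),\qquad G(aw)=\gamma_a(z)c_aG(w).
\end{equation}
Therefore
\[
\G_b=(\G-\G_{\bar b})\big(c_b\gamma_{\bar b}(z)\otimes W_b\big),\qquad
\G_{ab}=\big(\gamma_a(z)c_a\otimes W_a\big)\big(\G_b-\G_{\bar ab}+\one_{a=b}\G_\emptyset\big).
\]
These are $2\times2$ linear systems for $(\G_b,\G_{\bar b})$ and then for $(\G_{ab},\G_{\bar ab})$. We have $W_{\bar a}=W_a^*$ and $0\le W_aW_a^*\le1$. After diagonalizing $W_aW_a^*$, the claim follows once we know that
\[
1-x^2\gamma_a(z)c_a\gamma_{\bar a}(z)c_{\bar a}
\]
is invertible for all $a$, all $x\in[0,1]$ and all $|z|>\rho$.

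To see this, multiply the coefficients of one edge of type $a$ in $T$ by $x$. For $x=\pm1$ the resulting operator is unitarily equivalent to $A_T$, so by convexity it has norm at most $\rho$ for $|x|\le1$. Hence the Schur complement on the two ends of that edge,
\[
\begin{pmatrix}\gamma_a(z)^{-1}&-xc_a\\-xc_{\bar a}&\gamma_{\bar a}(z)^{-1}\end{pmatrix},
\]
is invertible. This proves the claim.

Now fix $a$. If $aw$ is reduced and ends in $e$, then \eqref{eq:rec} and \eqref{eq:factor} give
\[
G(w)\gamma_{\bar e}(\lambda)^{-1}\Phi(aw)=\sum_bG(wb)\gamma_{\bar b}(z)^{-1}\Phi(awb),
\]
summed over the $b$ for which $awb$ is reduced. Sum this over $w$, including the empty word. For large $|z|$ we get
\begin{equation}\label{eq:tele}
G_{a^+}(z)\gamma_{\bar a}(\lambda)^{-1}\Phi(a)=\sum_b\ \sum_{\substack{w\text{ ends in }b\\ aw\text{ reduced}}}G(w)\big(\gamma_{\bar b}(z)^{-1}-\gamma_{\bar b}(\lambda)^{-1}\big)\Phi(aw).
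\end{equation}
By \eqref{eq:bounded} and the Hahn--Banach theorem, there are bounded linear maps $\Lambda_b:\mathfrak A\to M_m(\C)$ with $\Lambda_b(q\otimes W_w)=q\,\Phi(aw)$ for the words in the inner sum. The right side of \eqref{eq:tele} is thus
\[
\sum_b\ \sum_{a':\ aa'\text{ reduced}}\Lambda_b\Big(\G_{a'b}(z)\cdot\big(\big(\gamma_{\bar b}(z)^{-1}-\gamma_{\bar b}(\lambda)^{-1}\big)\otimes1\big)\Big).
\]
This is analytic in $|z|>\theta$ and vanishes at $z=\lambda$. Since $G_{a^+}(\lambda)$ is invertible, $\Phi(a)=0$ for every $a$. This contradicts Proposition \ref{prop:main}.

\paragraph{Necessity.}
Suppose that $\lambda_A(\Gamma)\le\theta+o(1)$ a.a.s. Then $\|\E A^t\|_{\rm new}\le\theta^t+o(1)$.

We first bound the lift $\tilde M_t$ of $M_t$ to the universal cover of $H$. There each bipartite graph $H_e$ lifts to a family of $D$-regular trees. Choose a perfect matching in each of these trees independently, by uniform choices outward from a root. Every edge is then red with probability $1/D$. A path of reduced type uses at most one edge from each tree, so it is red with probability $D^{-j}$ if its length is $j$. Hence $\tilde M_t=\E\tilde A^t$ for this random factor, and $\|\tilde M_t\|\le\rho^t$.

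Suppose that \eqref{eq:moments} fails for some $t$. Along a subsequence, the self-adjoint operator $M_t$ then has a new unit eigenfunction $\phi$ whose eigenvalue has modulus at least $\theta^t+\varepsilon$. By Lemma \ref{lem:thin}, $\|\one_{Y_0}\phi\|=o(1)$.

The entry $A^t(x,y)$ is the sum of $A_T^t(w)$ over the red non-backtracking paths from $x$ to $y$, where $w$ is the type of the path. By Corollary \ref{cor:paths}, the entries of $\E A^t-M_t$ are $o(1)$ in all rows outside $Y_0$. Both operators have bounded range and bounded norm. So $\langle\phi,\E A^t\phi\rangle=\langle\phi,M_t\phi\rangle+o(1)$, a contradiction. \qed

\section{The Radius $\log\log n$}\label{sec:radius}

We prove Proposition \ref{prop:radius}. As noted in the introduction, for large $D$ there are $D$-hosts $H$ over the bouquet with $r=c\log n$ and $\mu(H)\le(2k-1)^{-1/2}$. Take $\ell$ of order $\sqrt{\log n}$. By \cite{ES63} there is a $2k$-regular graph $F$ with at most $\sqrt\ell$ vertices and girth at least $c'\log\log n$. By Petersen's $2$-factor theorem, $F$ is a covering of the bouquet.

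Choose a set $X$ of good vertices at mutual distances more than $5\ell$, with $2^{\ell/8}\le|X|\le2^{\ell/7}$ and $|X|$ divisible by $|V(F)|$. This can be done greedily, since there are at least $2^{r/3}$ good vertices. Identify $X$ with the vertex set of a disjoint union of copies of $F$, given by permutations $\pi_1,\dots,\pi_k$ of $X$.

For each $x\in X$ and $i\le k$, mark one edge of type $i$ leaving $x$, and let $y_{x,i}$ be its terminus. Form $H^*$ by redirecting the edges of type $i$ that enter $y_{x,i}$ to $\pi_i(x)$, and those that enter $\pi_i(x)$ to $y_{x,i}$. This only relabels one side of each bipartite graph $H_i$. So $\mu(H^*)=\mu(H)$, and the factors of the two hosts are the same sets of edges. In $H^*$ the marked edges form the copies of $F$.

The operation cuts each tree $B(x,2\ell)$, $x\in X$, into one central piece, containing the marked edges, and $2k$ outer pieces. It joins the central pieces according to $F$, and joins the outer pieces in pairs at single vertices. The only cycles in the resulting union are those of the copies of $F$. Therefore a ball of $H^*$ of radius $\frac{c'}{3}\log\log n$ is either a tree or a ball of $H$.

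Reveal the colours of the marked edges one at a time. By Lemma \ref{lem:marg}, applied in $H$, each is red with conditional probability at least $1/(2D)$. So the probability that no copy of $F$ is entirely red is at most
\[
\big(1-(2D)^{-k\sqrt\ell}\big)^{|X|/\sqrt\ell}=o(1).
\]
A red copy of $F$ is $2k$-regular, so no other red edge meets it. \qed

\section{Open Questions}

\begin{itemize}
\item Our error terms are only $o(1)$. Is a random $d$-factor of a Ramanujan graph of logarithmic girth exactly Ramanujan with probability bounded away from zero?
\item Take a uniformly random proper $d$-edge-colouring of a $d$-regular Ramanujan graph of large girth. Do the $d$ matchings converge strongly? Here an alternating walk has no freedom, so Section \ref{sec:switch} does not apply.
\item What replaces Theorem \ref{thm:reg} when a positive fraction of the vertices of the host lie on short cycles?
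\end{itemize}

\end{document}
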